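\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bav}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\var}{var}

\title{Clustering and fractal interfaces for stochastic PDEs\\
with slowly decaying correlations}
\author{Claude}
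\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nonlinear stochastic heat equation in dimension $d\ge2$, driven by a
Gaussian noise that is white in time and whose spatial covariance decays like
$|x|^{-\kappa}$ with $\kappa\le2$ and $\kappa<d$. This is the range in which the
Edwards--Wilkinson limit theorem of Gerolla, Hairer and Li no longer applies. For
nonlinearities with simple zeros at $0$ and $1$, we determine the scaling exponents at
every value of the coupling constant. The time average of $\E[u(1-u)]$ is of order
$t^{-(2-\kappa)/4}$ if $\kappa<2$ and of order $(\log t)^{-1/2}$ if $\kappa=2$. For
$\kappa<2$, the diffusively rescaled solutions are tight and every limit point takes only
the values $0$ and $1$. It solves a stochastic heat equation in which the noise acts through
a measure carried by the interface between the two phases. This interface has parabolic
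Hausdorff dimension $d+1+\kappa/2$.
\end{abstract}

\section{Introduction}

This article is concerned with the behaviour at large scales of the It\^o equation
\begin{equation}\label{e:SHE}
\partial_t u(t,x)=\tfrac12\Delta u(t,x)+\beta\sigma(u(t,x))\,\xi(t,x),
\qquad u(0,\cdot)\equiv\theta,
\end{equation}
on $\R^d$. The noise $\xi$ is Gaussian and white in time, and its spatial covariance $R$
decays like $|x|^{-\kappa}$. Gerolla, Hairer and Li \cite{GHL} proved that, for
$2<\kappa<d$ and small $\beta$, the solution approaches a stationary field and has Gaussian
fluctuations, described by the additive stochastic heat equation with Riesz noise. They left
the range $\kappa\le2$ open and suggested that non-trivial exponents should appear when
$\kappa<2$. The difficulty is that diffusive rescaling by a factor $\eps$ multiplies the
coupling constant by $\eps^{\kappa/2-1}$. For $\kappa<2$, the problem is therefore strongly
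coupled at large scales, however small $\beta$ is.

At $\kappa=2$, Dunlap, Hairer and Li \cite{DHL} studied the regime in which the coupling is
attenuated logarithmically; see \cite{CD} for dimension two. For $\kappa<2$, the available
results at fixed coupling concern mostly the linear case $\sigma(u)=u$. There, Lacoin
\cite{Lac} proved very strong disorder and superdiffusivity, and the predicted exponents
are those of \cite{MHKZ}.

We treat the case in which the solution is trapped between two zeros of $\sigma$. The main
example is $\sigma(u)=u(1-u)$, which is the noise coefficient of a gene frequency under
randomly fluctuating selection \cite{BEK}. With short-range noise, systems of this type
behave like the voter model. The two phases coexist when $d\ge3$ and cluster when $d\le 2$
\cite{CGr}. Clustering is logarithmically slow for the planar voter model \cite{CG}, and
on the line the interfaces become annihilating Brownian motions \cite{Tri,HOV}. The
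quantitative results rest on duality, which does not seem to be available here. We show that
slowly decaying correlations lead to a different behaviour, with exponents that depend only
on $\kappa$.

\subsection{Main results}

Throughout the article, we set $\delta=1-\kappa/2$ and make the following assumption.

\begin{assumption}\label{ass}
We have $d\ge2$, $\kappa\in(0,2]$ and $\kappa<d$. The noise is centred Gaussian with
$\E[\xi(t,x)\xi(s,y)]=\delta_0(t-s)R(x-y)$, where $R$ is continuous and positive definite, and:
\begin{enumerate}
\item[(i)] $\eps^{-\kappa}R(x/\eps)\to|x|^{-\kappa}$ as $\eps\to0$, for every $x\ne0$;
\item[(ii)] $R$ is smooth on $\{|x|>1\}$, where
$|\partial^\alpha R(x)|\le C_\alpha|x|^{-\kappa-|\alpha|}$ for every multi-index $\alpha$;
\item[(iii)] the spectral measure of $R$ dominates $c|k|^{\kappa-d}(1+|k|)^{-N}dk$ for some
$c,N>0$.
\end{enumerate}
The function $\sigma$ is Lipschitz continuous and
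$c\,v(1-v)\le\sigma(v)\le C\,v(1-v)$ on $[0,1]$. Finally, $\theta\in(0,1)$ and $\beta>0$
are arbitrary.
\end{assumption}

\begin{example}
One can take $R(x)=(1+|x|)^{-\kappa}$. Indeed, this is a multiple of
$\int_0^\infty s^{\kappa-1}e^{-s}e^{-s|x|}ds$, and $e^{-s|x|}$ has Fourier transform
proportional to $s(s^2+|k|^2)^{-(d+1)/2}$. Another example is
$(1+|x|^2)^{-\kappa/2}+ce^{-|x|}$ for any $c>0$. By an affine change of variable, our results
apply whenever $\theta$ lies between two consecutive simple zeros of $\sigma$.
\end{example}

The solution stays in $[0,1]$ and has mean $\theta$. Our first result gives the rate at
which it separates into two pure phases. We set
\[
V(t)=(1+t)^{\delta}\quad\text{if }\kappa<2,\qquad V(t)=\log(e+t)\quad\text{if }\kappa=2 .
\]

\begin{theorem}\label{thm:rate}
Under Assumption~\ref{ass}, there exists $C>0$ such that, for all $t\ge2$,
\begin{equation}\label{e:rate}
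\frac{1}{C\sqrt{V(t)}}\le\frac1t\int_0^t\E\big[u(s,0)(1-u(s,0))\big]\,ds
\le\frac{C}{\sqrt{V(t)}} .
\end{equation}
If $\kappa<2$, then moreover
$\E[u(t,0)(1-u(t,0))]\le Ct^{-(2-\kappa)/4}(\log t)^{3/2}$.
\end{theorem}

For $\kappa<2$, we describe the geometry of the two phases. Set
$u_\eps(t,x)=u(t/\eps^2,x/\eps)$, so that
\begin{equation}\label{e:resc}
\partial_tu_\eps=\tfrac12\Delta u_\eps+\mu_\eps\,\partial_tW_\eps,\qquad
\mu_\eps=\eps^{-\delta}\beta\sigma(u_\eps),
\end{equation}
where $W_\eps$ is a Wiener process with spatial covariance
$R_\eps=\eps^{-\kappa}R(\cdot/\eps)$. We view $u_\eps$ as an element of
$L^1_{\rm loc}(\R_+\times\R^d)$, $\mu_\eps$ as a Radon measure on $\R_+\times\R^d$ with the
vague topology, and $W_\eps$ as an element of $\mathcal C(\R_+,H^{-d}_{\rm loc})$. For a
function $U$ with values in $\{0,1\}$, let $\bar U_r(t,x)$ be its average over the cylinder
$Q_r(t,x)=\{|s-t|<r^2,\ |y-x|<r\}$. The \emph{interface} of $U$ is
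\[
\cI=\Big\{(t,x):\ t>0,\ \limsup_{r\to0}\bar U_r(t,x)\big(1-\bar U_r(t,x)\big)>0\Big\}.
\]

\begin{theorem}\label{thm:limit}
Suppose that Assumption~\ref{ass} holds with $\kappa<2$. Every sequence $\eps\to0$ has a
subsequence along which $(u_\eps,\mu_\eps,W_\eps)$ converges in law. Every limit $(U,\mu,W)$
has the following properties.
\begin{enumerate}
\item Almost surely, $U\in\{0,1\}$ almost everywhere and $\mu=\mu_t(dx)\,dt$.
\item In the filtration generated by the triple, $W$ is a Wiener process with spatial
covariance $|x-y|^{-\kappa}$, and
\begin{equation}\label{e:limit}
\partial_tU=\tfrac12\Delta U+\mu\,\partial_tW,\qquad U(0,\cdot)\equiv\theta .
\end{equation}
Here the equation is tested against $\chi\in\mathcal C_c^\infty(\R^d)$, and the last term is
the square integrable It\^o integral of $\chi\mu_t$ against $W$.
\item There exists $C>0$ such that, for all $r\in(0,1]$,
\[
C^{-1}r^{1-\kappa/2}\le\sup_{|z|\le r}\int_0^\infty e^{-t}\,
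\mathbb P\big(U(t,z)\ne U(t,0)\big)\,dt\le Cr^{1-\kappa/2}.
\]
\item Almost surely, $\mu$ is non-zero and carried by $\cI$, and $\cI$ has Hausdorff dimension
$d+1+\kappa/2$ for the parabolic metric $|t-s|^{1/2}+|x-y|$.
\end{enumerate}
\end{theorem}

\begin{remark}
Equation \eqref{e:limit} retains no trace of $\beta$ or $\sigma$. The measure $\mu$ takes
the place of the effective variance of \cite{GHL}, and is tied to $U$ by the constraint
$U\in\{0,1\}$. No drift has to be subtracted, although the coupling in \eqref{e:resc} diverges.
\end{remark}

\begin{remark}
The exponents can be guessed in the spirit of Ohta, Jasnow and Kawasaki \cite{OJK}. Let $X$
solve the additive equation $\partial_tX=\frac12\Delta X+\xi$, so that $X(t,x)$ has variance
of order $V(t)$. If $u$ resembles the indicator function of an excursion set of $X$, then
$\sigma(u)$ resembles a Dirac mass on a level set of $X$, whose mean is of order
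$V(t)^{-1/2}$. For $\kappa<2$, the field $X$ has Hurst index $\delta$ at large scales, so its
level sets have codimension $\delta$. This picture is not used in the proofs.
\end{remark}

\begin{remark}
We do not prove that the limit in Theorem~\ref{thm:limit} is unique, nor that $U$ is a
function of $W$. The lower bound in \eqref{e:rate} is only obtained after averaging in time.
Our results say nothing about the linear equation, for which a different scaling is expected.
\end{remark}

\subsection{Proof and organisation of the paper}

We call $\mu=\beta\sigma(u)$ the \emph{mobility}. Since $u$ is bounded, the mobility cannot be
large, and this gives the upper bound in \eqref{e:rate}. The difficulty lies in the lower
bound. The variance of $u$ is produced by the \emph{square} of the mobility, so a mobility
with a very small mean could produce it by being concentrated on rare events or on rare times.

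We exclude the first possibility by hypercontractivity, which allows us to replace the
mobilities at two distant points by their conditional expectations given an earlier time.
Such conditional expectations are central to the weak coupling analysis of \cite{DG,DHL}, and
our use of hypercontractivity is inspired by \cite{BKS}. The second possibility is excluded as
follows. Shifting time by $h$ amounts to replacing the initial condition by the solution at
time $h$. Once the phases have separated, this is a small change in $L^1$, and the dynamics is
an $L^1$ contraction on average. Together, these two estimates bound the amount of interface
at one scale by the mean mobility and the amount of interface at a much smaller scale. The
resulting recursion closes without any small parameter (Proposition~\ref{prop:main}).

\medskip\noindent\emph{Organisation}. Section~\ref{sec:prelim} contains estimates on the noise,
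the contraction property, and bounds on the mobility. Theorem~\ref{thm:rate} is proved in
Section~\ref{sec:rate} and Theorem~\ref{thm:limit} in Section~\ref{sec:limit}.

\subsubsection*{Notation and conventions}
\begin{enumerate}
\item The constants in $\lesssim$ and $\asymp$, as well as $c,C>0$, depend only on the data of
Assumption~\ref{ass}, unless indicated otherwise. We write $\|\cdot\|_p$ for the norm of
$L^p(\Omega)$.
\item We write $p_t$ for the heat kernel of $\frac12\Delta$, $P_t$ for its semigroup, and
$u_t=u(t,\cdot)$.
\item We set $(f,g)_R=\iint f(x)g(y)R(x-y)\,dx\,dy$ and $\|f\|_R^2=(f,f)_R$.
\item We fix an even probability density $\psi\in\mathcal C_c^\infty(B(0,1))$ and set
$\psi_r=r^{-d}\psi(\cdot/r)$.
\item We set $I(a)=a\sqrt{\log(e/a)}$, which is increasing and concave on $[0,1]$.
\item The function $V$ is increasing and $V(\lambda t)\le\lambda V(t)$ for $\lambda\ge1$.
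Note also that $d>\kappa+\delta$.
\end{enumerate}

\section{Preliminary estimates}\label{sec:prelim}

We extend $\sigma$ by zero outside $[0,1]$. We shall also need the equation with the noise
\emph{switched off outside} a Borel set $B$, in which case the mobility is
$\mu=\beta\sigma(u)\1_B$. In all cases, solutions are understood in the mild sense,
\[
u(t,x)=P_tu_0(x)+\int_0^t\!\!\int p_{t-s}(x-y)\mu(s,y)\,\xi(ds,dy).
\]
Since $\|f\|_R^2\le R(0)\|f\|_{L^1}^2$, the usual Picard iteration \cite{Dal} gives a unique
continuous solution for every continuous $u_0\colon\R^d\to[0,1]$. It has the Markov property and
is a function of the noise in $\R_+\times B$.

\subsection{Estimates on the noise}

\begin{lemma}\label{lem:noise}
Let $r\ge1/2$ and $f,g\in L^1(\R^d)$.
\begin{enumerate}
\item[(a)] Uniformly over $x\in\R^d$ and over $\chi$ in a bounded subset of
$\mathcal C_c^\infty(\R^d)$,
\[
\Big|\int f(y)\,\chi\Big(\frac{y-x}r\Big)dy\Big|\lesssim r^{\kappa/2}\|f\|_R .
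\]
\item[(b)] If $f$ and $g$ are supported in balls of radius $r$ whose centres are at distance
$\ell\ge8r$, then $|(f,g)_R|\le C_0(r/\ell)^\kappa\|f\|_R\|g\|_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w(k)=|k|^{\kappa-d}(1+|k|)^{-N}$, so that $\int|\hat f|^2w\lesssim\|f\|_R^2$. For $N'$
large enough,
\begin{equation}\label{e:w}
\int(1+r|k|)^{-2N'}w(k)^{-1}dk\lesssim r^{\kappa-2d}.
\end{equation}
The Fourier transform of $\chi(\cdot/r)$ is bounded by a multiple of $r^d(1+r|k|)^{-N'}$, so
(a) follows from Plancherel's identity and Cauchy--Schwarz. For (b), multiply $R(x-y)$ by
smooth cut-offs in $x$ and in $y$, equal to $1$ on the respective balls and supported in the
doubled balls. By Assumption~\ref{ass}(ii), the Fourier transform of the resulting kernel is
bounded by a multiple of $r^{2d}\ell^{-\kappa}(1+r|k|)^{-N'}(1+r|k'|)^{-N'}$. It remains to apply
Cauchy--Schwarz and \eqref{e:w} in each of the two variables.
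\end{proof}

We recall Nelson's theorem \cite[Ch.~5]{Jan}. Let $H_1,H_2$ be closed subspaces of a Gaussian
Hilbert space such that the orthogonal projection from $H_2$ to $H_1$ has norm at most
$\varrho\le 1$. Then conditional expectation given $H_1$ is a contraction from the
$H_2$-measurable functions in $L^p$ to $L^q$, whenever $1<p\le q$ and $\varrho^2(q-1)\le p-1$.
We take $p=1+\varrho$ and $q=1+1/\varrho$, which are conjugate. If $F$ and $G$ are functions of
the noise in the two balls of Lemma~\ref{lem:noise}(b), it follows that
\begin{equation}\label{e:nelson}
\E|FG|\le\|F\|_{1+\varrho}\|G\|_{1+\varrho}
\qquad\text{whenever}\quad C_0(r/\ell)^\kappa\le\varrho\le1 .
\end{equation}

\subsection{Contraction and bounds on the mobility}

In this subsection, $u$ and $u'$ are two solutions with deterministic initial conditions. They
are driven by the same noise, switched off outside sets $B$ and $B'$ respectively (possibly
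$\R^d$). We write $w=u-u'$ and $\nu=\mu-\mu'$. The first lemma is the classical argument of
Yamada and Watanabe.

\begin{lemma}\label{lem:L1}
If $\1_B=\1_{B'}$ on an open set $O$, then $\E\,w_+$ and $\E|w|$ are subsolutions of the heat
equation on $(0,\infty)\times O$. In particular, solutions take values in $[0,1]$, and if
$B=B'$ then
\begin{equation}\label{e:L1}
\E|w_t|\le P_t|w_0| .
\end{equation}
\end{lemma}

\begin{proof}
Let $F(v)=\frac12(v+\sqrt{v^2+h^2})$ and $w^\eta=\psi_\eta*w$. On $O$ we have
$|\nu|\lesssim|w|$. By It\^o's formula and the convexity of $F$, at points whose distance to
$O^c$ exceeds $\eta$,
\[
\big(\partial_t-\tfrac12\Delta\big)\E F(w^\eta)\le C\,
\E\big[F''(w^\eta)(\psi_\eta*|w|)^2\big].
\]
As $\eta\to0$, the right-hand side converges to $C\,\E[F''(w)w^2]\le Ch$. Letting $h\to0$
proves the claim for $w_+$, and hence for $|w|$. The remaining statements follow from the
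maximum principle, since the constants $0$ and $1$ are solutions.
\end{proof}

The next lemma is where the slow decay of $R$ enters.

\begin{lemma}\label{lem:mob}
Let $r\ge1$, $\rho=r^2$ and $x\in\R^d$. Then
\begin{equation}\label{e:mob2}
\frac1\rho\int_0^\rho\E\big[(\psi_r*\nu_s)(x)^2\big]ds\lesssim\frac1{V(\rho)}\cdot
\frac1{r^{d+2}}\int_0^{2\rho}\!\!\int_{B(x,2r)}\var w(t,y)\,dy\,dt .
\end{equation}
Furthermore, let $F=P_\rho w_\rho(x)-a$, where $a$ is any constant such that $|F|\le1$. Then
\begin{equation}\label{e:mob1}
\Big|\frac1\rho\int_0^\rho\E\big[(\psi_r*\nu_s)(x)\big]ds\Big|\lesssim
\rho^{-\delta/2}I(\E|F|).
\end{equation}
\end{lemma}

\begin{proof}
For $\tau\in[1/2,\rho]$, write
\[
(\psi_r*\nu_s)(x)=\int_{B(x,2r)}\int p_\tau(y-y')\nu_s(y')\,\chi_{\tau,y}(y')\,dy'dy,\qquad
\chi_{\tau,y}(y')=\frac{\psi_{\sqrt\tau}(y-y')\psi_r(x-y')}{p_\tau(y-y')} .
\]
The functions $r^d\chi_{\tau,y}(y+\sqrt\tau\,\cdot)$ form a bounded subset of
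$\mathcal C_c^\infty$. By Lemma~\ref{lem:noise}(a) and Jensen's inequality,
\[
\tau^{-\kappa/2}(\psi_r*\nu_s)(x)^2\lesssim r^{-d}\int_{B(x,2r)}\|p_\tau(y-\cdot)\nu_s\|_R^2\,dy .
\]
We integrate over $\tau\in[1/2,\rho]$ and $s\in[0,\rho]$. Since
$\int_{1/2}^\rho\tau^{-\kappa/2}d\tau\asymp V(\rho)$ and
$\var w(t,y)=\int_0^t\E\|p_{t-s}(y-\cdot)\nu_s\|_R^2ds$, this gives \eqref{e:mob2}.

The variable $F-\E F$ is the It\^o integral of $Z_s=p_{2\rho-s}(x-\cdot)\nu_s$ over
$s\in[0,\rho]$. Apply Lemma~\ref{lem:noise}(a) to $\psi_r/p_{2\rho-s}$. The Riesz
representation theorem then provides deterministic $f_s$ in the Hilbert space of
$(\cdot,\cdot)_R$, with $\|f_s\|_R\lesssim\rho^{\kappa/4}$ and
$(\psi_r*\nu_s)(x)=(Z_s,f_s)_R$. The Wiener integral $G$ of $f$ over $[0,\rho]$ has variance
$O(\rho^{2-\delta})$, and $\E[FG]=\int_0^\rho\E(\psi_r*\nu_s)(x)\,ds$. Splitting according to
whether $|G|\le K\|G\|_2$ gives $|\E[FG]|\lesssim\|G\|_2(K\,\E|F|+e^{-K^2/2})$. The choice
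$K^2=2\log(e/\E|F|)$ proves \eqref{e:mob1}.
\end{proof}

We will often take $u'=0$, and use that a random variable $Y\in[0,1]$ with mean $a$ satisfies
\begin{equation}\label{e:bern}
\var Y\le a(1-a),\qquad\E|Y-a|\le2a(1-a).
\end{equation}

\subsection{Two-point functions}

From now on, $u$ denotes the solution to \eqref{e:SHE}, which is stationary in space. Let
$\mathsf d(a,b)=a(1-b)+b(1-a)$ and set
\begin{gather*}
n(t)=\E\mu(t,0),\qquad\Gamma(t,z)=\E[\mu(t,0)\mu(t,z)],\qquad
D(t,z)=\E\,\mathsf d\big(u(t,0),u(t,z)\big),\\
A(t,\rho)=\E\big[P_\rho u_t(0)\,(1-P_\rho u_t(0))\big]=\frac12\int p_{2\rho}(z)D(t,z)\,dz .
\end{gather*}
Thus $A(t,r^2)$ measures how much of space lies within distance $r$ of both phases. Note that
$A(t,0)\asymp n(t)$ and $0\le\Gamma(t,z)\lesssim n(t)$.

\begin{lemma}\label{lem:A}
The function $A(t,\cdot)$ is non-decreasing. For $\lambda\ge1$ and $r,h,\rho>0$,
\begin{gather}
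A(t,\lambda\rho)\lesssim\sqrt\lambda\,A(t,\rho),\qquad
A(t,r^2)\asymp\sup_{|z|\le r}D(t,z),\label{e:Asub}\\
\E|u(t,z)-u(t,0)|\le D(t,z),\qquad\E|u(t+h,0)-u(t,0)|\le2A(t,h),\label{e:incr}\\
A(t,\rho)=A(t+\rho,0)+\int_0^\rho\!\!\int p_{2(\rho-s)}(z)R(z)\Gamma(t+s,z)\,dz\,ds .
\label{e:ident}
\end{gather}
The bounds \eqref{e:Asub} also hold for averages of $A$ and $D$ over $t$.
\end{lemma}

\begin{proof}
Monotonicity follows from Jensen's inequality. On $[0,1]$, the function $\mathsf d$ dominates
$|a-b|$ and satisfies the triangle inequality, since it is the probability that two independent
Bernoulli variables differ. Hence $D(t,\cdot)$ is subadditive, and so is any average of it
over $t$. The inequality $D(t,kz)\le kD(t,z)$ for $k\in\mathbb N$ gives the first bound in
\eqref{e:Asub} and the upper bound on $A(t,r^2)$. The lower bound follows by averaging
$D(t,z)\le D(t,y)+D(t,z-y)$ over $|y|\le r$. Since $\mathsf d$ is affine in each variable,
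\[
\E\,\mathsf d\big(u(t+h,0),u(t,0)\big)=\E\,\mathsf d\big(P_hu_t(0),u(t,0)\big)=2A(t,h/2),
\]
which gives \eqref{e:incr}. Finally, \eqref{e:ident} is It\^o's isometry for the mild
formulation started at time $t$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rate}}\label{sec:rate}

Fix $T\ge1$; all bounds below are uniform in $T$. For a function $f\ge0$ of time, we write
$\av f=T^{-1}\int_0^\infty e^{-t/T}f(t)\,dt$. For $0\le s\le T$,
\begin{equation}\label{e:shift}
\av{f(\cdot+s)}\le e\av f,\qquad\av f\le\av{f(\cdot+s)}+\frac1T\int_0^sf(t)\,dt .
\end{equation}
We set $\bar n=\av n$, $\bar A(\rho)=\av{A(\cdot,\rho)}$, $\bar\Gamma(z)=\av{\Gamma(\cdot,z)}$, and
\[
\gamma(\ell)=\ell^{-d}\int_{|z|\le\ell}\bar\Gamma(z)\,dz .
\]
We will use the elementary bounds
\begin{equation}\label{e:elem}
\bar A(1)\lesssim\bar n,\qquad\gamma(\ell)\lesssim\bar n,\qquad
\gamma(\ell)\lesssim\gamma(\ell')\quad\text{for }\ell'\le\ell .
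\end{equation}
The first two follow from \eqref{e:ident} and $\Gamma\lesssim n$. For the third, cover
$B(0,2\ell)$ by $O((\ell/\ell')^d)$ balls of radius $\ell'/2$, and apply Cauchy--Schwarz to the
masses that $\mu_t$ gives to them.

\subsection{Estimates on a block}

Let $r\ge1$ and $\rho=r^2\le T$. For a deterministic initial condition $\phi$, let $u^\phi$ be
the solution driven by an independent copy of the noise, and let $\bE$ denote expectation over
that copy. Set
\[
m_s(x)=\big(\psi_r*\beta\sigma(u^\phi_s)\big)(x),\qquad j_s(x)=j^\phi_s(x)=\bE\,m_s(x).
\]
For a quantity $f(\phi,s)$, we write
\[
\bav f=\Big\langle t\mapsto\frac1\rho\int_0^\rho\E f(u_t,s)\,ds\Big\rangle .
\]
By the Markov property, $\bav{\bE\,m(0)m(z)}$ is the average over $s\in[0,\rho]$ of
$\av{(\psi_r*\psi_r*\Gamma)(\cdot+s,z)}$. Similarly, $\bav{j(0)}\le e\bar n$. From
\eqref{e:mob2} with $u'=0$ and from \eqref{e:bern}, we obtain
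\begin{equation}\label{e:Q}
\sup_\phi\frac1\rho\int_0^\rho\bE\,m_s(x)^2ds\lesssim\frac1{V(\rho)},\qquad
q:=\bav{\bE\,m(0)^2}\lesssim\frac{\bar A(\rho)}{V(\rho)} .
\end{equation}

We first show that the conditional mean $j$ is not concentrated on rare times.

\begin{lemma}\label{lem:time}
For $0<h\le\rho$,
\begin{equation}\label{e:timereg}
\bav{|j_{s+h}(0)-j_s(0)|^2}\lesssim\frac{\bar A(h)}{V(\rho)} .
\end{equation}
Consequently, for $1\le h\le\rho$,
\begin{equation}\label{e:j2}
\bav{j(0)^2}\lesssim\frac{\bar n}{\sqrt{V(h)}}+\frac{\bar A(h)}{V(\rho)} .
\end{equation}
\end{lemma}

\begin{proof}
By the Markov property, $j^\phi_{s+h}=\bE\,j_s^{\phi'}$ with $\phi'=u_h^\phi$. We condition on
$\phi'$ and apply \eqref{e:mob2} to the two solutions started from $\phi$ and $\phi'$. By
\eqref{e:L1}, their difference satisfies $\var w_t\le\E|w_t|\le P_t|\phi'-\phi|$. Jensen's
inequality therefore gives
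\[
\frac1\rho\int_0^\rho|j_{s+h}(0)-j_s(0)|^2ds\lesssim\frac1{V(\rho)r^{d+2}}
\int_0^{2\rho}\!\!\int_{B(0,2r)}P_t\big(\bE|u_h^\phi-\phi|\big)(y)\,dy\,dt .
\]
Averaging over $\phi$ and using \eqref{e:incr} proves \eqref{e:timereg}.

Let $\tilde\jmath_s=h^{-1}\int_s^{s+h}j_{s'}(0)\,ds'$. Since $\sqrt h\le r$, the function $\psi_r$
is bounded by a multiple of the average of $\psi_{\sqrt h}(\cdot-y)$ over $|y|\le2r$. The Markov
property at time $s$ and the first bound in \eqref{e:Q}, used at scale $\sqrt h$, thus give the
deterministic bound $\tilde\jmath_s\lesssim V(h)^{-1/2}$. To conclude, we use
$j^2\le2j\tilde\jmath+(j-\tilde\jmath)^2$, and bound the last term by \eqref{e:timereg} and the
monotonicity of $\bar A$.
\end{proof}

The second estimate replaces $m$ by $j$ at distant points.

\begin{lemma}\label{lem:dec}
Let $L\ge1$, $|z|\ge8Lr$ and $C_0(Lr/|z|)^\kappa\le\varrho\le1$. With $\eta=2\varrho/(1+\varrho)$,
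\begin{equation}\label{e:dec}
\bav{\bE\,m(0)m(z)}\le\bav{j(0)j(z)}^{1-\eta}q^\eta+Ce^{-cL^2}\frac{\bar A(\rho)}{V(\rho)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde u$ be the solution started from $\phi$ with the noise switched off outside
$B(0,Lr)$. Let $\tilde m$ be the analogue of $m(0)$ for $\tilde u$, and set
$e_0=\|m(0)-\tilde m\|_2$, where norms refer to $\bE$. Define $\tilde m'$ and $e_z$ in the same
way, using the ball $B(z,Lr)$.

Let $v(s,y)$ be the average of $\bE|u^\phi-\tilde u|(s,y)$ over $\phi=u_t$, with respect to
$\av{\E\,\cdot}$. Both solutions have mean $P_s\phi$, so \eqref{e:bern} gives
$v\le4\bar A(2\rho)$ on $[0,2\rho]\times\R^d$. Moreover, $v$ vanishes at time $0$, and it is a
subsolution of the heat equation in $B(0,Lr)$ by Lemma~\ref{lem:L1}. Hence $v(s,y)$ is at most
$4\bar A(2\rho)$ times the probability that a Brownian motion started at $y$ visits
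$B(0,Lr)^c$ by time $2\rho$. For $|y|\le2r$, this probability is $O(e^{-cL^2})$. By
\eqref{e:mob2} and stationarity,
\begin{equation}\label{e:loc}
\bav{e_z^2}=\bav{e_0^2}\lesssim e^{-cL^2}\bar A(\rho)/V(\rho).
\end{equation}
Applying \eqref{e:nelson} to $\tilde m$ and $\tilde m'$, and then the triangle inequality, we get
\[
\bE\,m(0)m(z)\le\|m(0)\|_{1+\varrho}\|m(z)\|_{1+\varrho}
+2\big(e_0\|m(z)\|_2+e_z\|m(0)\|_2+e_0e_z\big).
\]
Since $m\ge0$, interpolation gives $\|m\|_{1+\varrho}\le j^{1-\eta}\|m\|_2^\eta$. The claim now
follows from H\"older's inequality for $\bav\cdot$, together with \eqref{e:Q} and \eqref{e:loc}.
\end{proof}

\subsection{Main estimate}

\begin{proposition}\label{prop:main}
For $1\le\rho_*\le T$, set $b=\bar n+\rho_*/(T\sqrt{V(\rho_*)})$. Then
\[
\bar A(\rho)\lesssim b\sqrt{V(\rho)}\quad\text{for }1\le\rho\le\rho_*,\qquad
\gamma(\ell)\lesssim\frac b{\sqrt{V(\ell^2\wedge\rho_*)}}\quad\text{for }\ell>0 .
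\]
\end{proposition}

\begin{proof}
Let $S=\sup_{1\le\rho\le\rho_*}\bar A(\rho)/\sqrt{V(\rho)}$, which is finite. We fix two large
constants $M$ and $K$ at the end of the proof. Until then, implicit constants do not depend on
them.

Let $1\le\rho=r^2\le\rho_*$, and choose $h\in[1,\rho]$ with $V(h)=\max\{V(1),V(\rho)/K\}$. By the
definition of $S$ if $h>1$, and by \eqref{e:elem} if $h=1$, we have
$\bar A(h)\lesssim S\sqrt{V(\rho)/K}+\bar n$. Thus \eqref{e:j2} and \eqref{e:Q} give
\[
\sqrt{V(\rho)}\,\bav{j(0)^2}\lesssim\sqrt K\,\bar n+\frac S{\sqrt K},\qquad
\sqrt{V(\rho)}\,q\lesssim S .
\]
For $M$ large and $|z|\ge Mr$, Lemma~\ref{lem:dec} applies with $L=\sqrt M$ and $\varrho=1/3$,
that is $\eta=1/2$. Also $\bav{j(0)j(z)}\le\bav{j(0)^2}$ by stationarity. We combine this with
the second inequality in \eqref{e:shift}, whose last term is $O(\rho/(TV(\rho)))$ by
\eqref{e:Q}. This yields, for $|z|\ge Mr$,
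\begin{equation}\label{e:H}
(\psi_r*\psi_r*\bar\Gamma)(z)\lesssim\frac H{\sqrt{V(r^2)}},\qquad
H=K^{1/4}\sqrt{Sb}+\big(K^{-1/4}+e^{-cM}\big)S+b .
\end{equation}

Since $\bar\Gamma\ge0$, its integral over the shell $\{2Mr\le|z|\le4Mr\}$ is at most the integral
of $\psi_r*\psi_r*\bar\Gamma$ over $\{Mr\le|z|\le5Mr\}$. We sum \eqref{e:H} over dyadic
$r\ge1$ with $2Mr\le\ell$, use $V(M^2r^2)\le M^2V(r^2)$, and bound $\bar\Gamma$ by a multiple of
$\bar n$ on $\{|z|\le2M\}$. The result is
\begin{equation}\label{e:gam}
\gamma(\ell)\lesssim\frac{M^db+MH}{\sqrt{V(\ell^2\wedge\rho_*)}}
\end{equation}
for $1\le\ell\le\sqrt{\rho_*}$. By \eqref{e:elem}, this extends to all $\ell>0$.

We now return to $\bar A$. Since $d/2+\delta/4>1$, inserting the factor $(\rho/s)^{\delta/4}\ge1$
shows that
\[
\int_0^\rho p_{2s}(z)\,ds\lesssim|z|^{2-d}\big(\sqrt\rho/|z|\big)^{\delta/2}e^{-|z|^2/(8\rho)} .
\]
We average \eqref{e:ident} in time and decompose the integral into dyadic shells. For
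$1\le\rho\le\rho_*$, this gives
\[
\bar A(\rho)\lesssim\rho^{\delta/4}\bar n+\sum_{\ell=2^k\ge1}\ell^{2\delta}
\big(\sqrt\rho/\ell\big)^{\delta/2}e^{-c\ell^2/\rho}\gamma(\ell)
\lesssim\sqrt{V(\rho)}\,\big(M^db+MH\big).
\]
The last step uses \eqref{e:gam}. For $\kappa<2$, the sum is geometric and dominated by
$\ell\asymp\sqrt\rho$. For $\kappa=2$, it reduces to
$\sum_{k\lesssim V(\rho)}k^{-1/2}\lesssim\sqrt{V(\rho)}$. We have shown that
\[
S\le C\Big(M^db+MK^{1/4}\sqrt{Sb}+M\big(K^{-1/4}+e^{-cM}\big)S\Big).
\]
Choose first $M$ and then $K$ so that $CM(K^{-1/4}+e^{-cM})\le1/2$. Then $S\lesssim b$, hence
$H\lesssim b$, and the bound on $\gamma$ follows from \eqref{e:gam}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Recall that $\E[u(1-u)](t,0)\asymp n(t)$. The first bound in \eqref{e:Q} with $\phi\equiv\theta$
gives
\begin{equation}\label{e:upper}
\int_0^tn(s)\,ds\lesssim\frac t{\sqrt{V(t)}},\qquad t\ge1,
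\end{equation}
which is the upper bound in \eqref{e:rate}. In particular, $\bar n\lesssim V(T)^{-1/2}$.
Proposition~\ref{prop:main} with $\rho_*=T$ then yields, for $0\le\rho\le T$ and $\ell>0$,
\begin{equation}\label{e:apriori}
\bar A(\rho)\lesssim\sqrt{\frac{V(\rho)}{V(T)}},\qquad
\gamma(\ell)\lesssim\frac1{\sqrt{V(T)V(\ell^2\wedge T)}} .
\end{equation}

\emph{Lower bound.} Let $\lambda\ge1$. We use It\^o's isometry, the identity
$\av{\int_0^\cdot f}=T\av f$, and the bound
$\sup_{s\ge\lambda T}p_{2s}(z)\lesssim(\sqrt{\lambda T}+|z|)^{-d}$. Together with
\eqref{e:apriori} and $d>\kappa+\delta$, they give
\[
\theta(1-\theta)-\bar A(\lambda T)=\av{\var P_{\lambda T}u_t(0)}\lesssim
T\sum_{\ell\in2^{\mathbb Z}}\frac{\ell^{d-\kappa}\gamma(\ell)}{(\sqrt{\lambda T}+\ell)^d}
\lesssim\frac{T(\lambda T)^{-\kappa/2}}{V(T)}\lesssim\lambda^{-\kappa/2}.
\]
Fixing $\lambda$ large and using \eqref{e:Asub}, we find that $\bar A(\eta T)\gtrsim\sqrt\eta$
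for all $\eta\in(0,1]$. On the other hand, if $\eta T\ge1$, Proposition~\ref{prop:main} with
$\rho=\rho_*=\eta T$ gives $\bar A(\eta T)\lesssim\sqrt{V(T)}\,\bar n+\eta$. Fixing $\eta$ small,
we conclude that
\begin{equation}\label{e:lower}
\bar n\gtrsim V(T)^{-1/2}
\end{equation}
for all large $T$. By \eqref{e:upper}, times larger than $\Lambda T$ contribute at most
$Ce^{-\Lambda/2}V(T)^{-1/2}$ to $\bar n$. For $\Lambda$ large, this shows that
$\int_0^{\Lambda T}n\gtrsim T/\sqrt{V(T)}$, which is the lower bound in \eqref{e:rate} for large
$t$. For bounded $t$, it holds because $n$ is continuous and $n(0)>0$.

\emph{Pointwise bound.} Let $\kappa<2$ and $t\ge2$, and set $N(h)=h^{-1}\int_t^{t+h}n$. Given
$h\in[1,t]$, the bound \eqref{e:apriori} with $T=t$ provides $t_0\in[0,t]$ such that
$A(t_0,h)\lesssim(h/t)^{\delta/2}$. Let $v$ and $v'$ be the solutions started from $u_{t_0}$ and
$u_{t_0+h}$, driven by a common independent noise. They have the laws of $u_{t_0+\cdot}$ and
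$u_{t_0+h+\cdot}$. By \eqref{e:incr} and \eqref{e:L1}, we have $\E|v-v'|\lesssim(h/t)^{\delta/2}$
everywhere. We apply \eqref{e:mob1} with $\rho=h$ and $a=0$, conditionally on the values of $v$
and $v'$ at time $t-t_0$. Since $I$ is concave,
\[
|N(h)-N(2h)|\lesssim h^{-\delta/2}I\big((h/t)^{\delta/2}\big)\lesssim t^{-\delta/2}\sqrt{\log t}.
\]
For $h\in[t,2t]$, we have $N(h)\lesssim t^{-\delta/2}$ by \eqref{e:upper}. Summing over dyadic $h$
gives $N(1)\lesssim t^{-\delta/2}(\log t)^{3/2}$. Finally, \eqref{e:ident} shows that
$n(t)\lesssim A(t,\rho)\lesssim n(t+\rho)+N(1)$ for $\rho\le1$. Integrating over $\rho$ gives
$n(t)\lesssim N(1)$.
\end{proof}

\section{The scaling limit}\label{sec:limit}

In this section, $\kappa<2$. We take $T=\eps^{-2}$ and use the notation of the previous sections
for the rescaled pair $(u_\eps,\mu_\eps)$, so that now $\av f=\int_0^\infty e^{-t}f(t)\,dt$. The
bounds \eqref{e:apriori} and \eqref{e:lower} read, for $\eps$ small and $\rho\le1$,
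\begin{equation}\label{e:scaled}
\bar n\asymp1,\qquad\bar A(\rho)\lesssim(\eps^2+\rho)^{\delta/2},\qquad
\gamma(\ell)\lesssim(\ell\wedge1)^{-\delta}.
\end{equation}
By scaling, \eqref{e:mob1}, \eqref{e:Q}, \eqref{e:timereg} and \eqref{e:dec} hold for
$\eps\le r\le1$, with $V(\rho)$ replaced by $\rho^\delta$. We write $m^r=\psi_r*\mu_\eps$. By
\eqref{e:scaled}, for $r\le1$,
\begin{equation}\label{e:mr}
\av{\E\,m^r(t,0)^2}\lesssim r^{-\delta}.
\end{equation}

\subsection{Identification of the limiting equation}

To pass to the limit in the stochastic integral, we approximate $\mu_\eps$ by a simple process.
Let $\nu^{r,h}(t,x)$ be the average of $m^r(\cdot,x)$ over $[(k-1)h,kh]$ when $t\in[kh,(k+1)h)$
and $k\ge1$. For $t<h$, set $\nu^{r,h}=0$.

\begin{lemma}\label{lem:approx}
For every $\chi\in\mathcal C_c^\infty(\R^d)$ and $t_0>0$,
\[
\lim_{r\to0}\limsup_{h\to0}\limsup_{\eps\to0}\ \E\int_0^{t_0}
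\big\|\chi\,(\mu_\eps-\nu^{r,h})(t)\big\|_{R_\eps}^2\,dt=0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: smoothing in space.} Let $K_\eps(z)=R_\eps(z)\int\chi(x)\chi(x+z)\,dx$. By
stationarity,
\[
\av{\E\|\chi(\mu_\eps-m^r)\|_{R_\eps}^2}=\int\big(K_\eps-2\psi_r*K_\eps+\psi_r*\psi_r*K_\eps\big)(z)
\,\bar\Gamma(z)\,dz .
\]
For $\eps\le r\le1$, the kernel in brackets has bounded support, and Assumption~\ref{ass}(ii)
shows that it is $O(|z|^{-\kappa}(1\wedge r/|z|))$. By \eqref{e:scaled}, the integral is bounded by
a multiple of the sum of $\ell^{d-\kappa-\delta}(1\wedge r/\ell)$ over dyadic $\ell\lesssim1$. This
vanishes as $r\to0$.

We now fix $r$ and allow constants to depend on it. Since $|R_\eps(z)|\lesssim|z|^{-\kappa}$ is
locally integrable, $\|\chi f\|_{R_\eps}\lesssim\|\chi f\|_{L^2}$. It therefore remains to show
that, with $f_h(t)=\E|m^r(t+h,0)-m^r(t,0)|^2$,
\begin{equation}\label{e:goal}
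\lim_{h\to0}\limsup_{\eps\to0}\Big(\int_0^h\E\,m^r(t,0)^2dt+\sup_{h'\le h}\av{f_{h'}}\Big)=0 .
\end{equation}
We use blocks at a much smaller scale $r'$, with $\eps\le r'$ and $\rho=r'^2$. The symbols $m$,
$j$, $q$ and $\bav\cdot$ refer to this scale. Since
$m^r(t,0)\lesssim\int_{B(0,2)}m^{r'}(t,y)\,dy$, the first bound in \eqref{e:Q} gives
\begin{equation}\label{e:init}
\int_0^\rho\E\,m^r(t,0)^2dt\lesssim\rho^{1-\delta},
\end{equation}
which takes care of the first term in \eqref{e:goal}. Furthermore,
$|\psi_r-\psi_r*\psi_{r'}|\lesssim r'\1_{B(0,2)}$, so that
\begin{equation}\label{e:moll}
\av{\E|m^r-\psi_r*m^{r'}|^2(t,0)}\lesssim r'^2 .
\end{equation}

\emph{Step 2: the mobility is predictable.} We claim that
\begin{equation}\label{e:pred}
\bav{\bE|\psi_r*(m-j)|^2(0)}=\int(\psi_r*\psi_r)(z)
\Big(\bav{\bE\,m(0)m(z)}-\bav{j(0)j(z)}\Big)dz
\end{equation}
vanishes as $r'\to0$, uniformly over $\eps\le r'$. By \eqref{e:scaled}, the region
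$|z|\le\sqrt{r'}$ contributes at most $Cr'^{(d-\delta)/2}$. Outside of it, we apply \eqref{e:dec}
with $L=\log(1/r')$ and $\varrho=C_0(L\sqrt{r'})^\kappa$. We have $q\lesssim r'^{-\delta}$, so
$(q\vee1)^\eta\to1$, and the error term in \eqref{e:dec} tends to zero. Since
$x^{1-\eta}\le x+\eta$ for $x\ge0$, the bracket in \eqref{e:pred} is at most
$o(1)(1+\bav{j(0)j(z)})$. The claim follows, because
\[
\int(\psi_r*\psi_r)(z)\bav{j(0)j(z)}\,dz\le\bav{\bE(\psi_r*m)^2(0)}\lesssim1 .
\]

\emph{Step 3: continuity in time.} Let $h\le\rho/2$. We average the second inequality in
\eqref{e:shift}, applied to $f_h$, over $s\in[0,\rho/2]$, and bound its last term by
\eqref{e:init}. At both times $t+s$ and $t+s+h$, we then replace $m^r$ by $\psi_r*j$, using
\eqref{e:moll} and Step~2. By \eqref{e:timereg}, this gives
\[
\av{f_h}\lesssim o(1)+\rho^{-\delta}\bar A(h),
\]
where $o(1)$ vanishes as $r'\to0$, uniformly over $\eps\le r'$ and $h\le\rho/2$. Letting
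$\eps\to0$, then $h\to0$, and finally $r'\to0$ proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}, tightness and parts 1 and 2]
By Lemma~\ref{lem:A} and \eqref{e:scaled}, for $h,|z|\le1$,
\begin{equation}\label{e:modulus}
\av{\E|u_\eps(t+h,z)-u_\eps(t,0)|}\lesssim(\eps^2+h+|z|^2)^{\delta/2}.
\end{equation}
Since $0\le u_\eps\le1$, the Kolmogorov--Riesz criterion shows that $u_\eps$ is tight in
$L^1_{\rm loc}$ along any sequence $\eps\to0$. The measures $\mu_\eps$ are tight because
$\bar n\lesssim1$. Since $R_\eps\to|\cdot|^{-\kappa}$ in $L^1_{\rm loc}$, the Gaussian processes
$W_\eps$ converge in law to a Wiener process with this covariance.

Let $(U,\mu,W)$ be a limit point. It is stationary in space, and expressions such as
$\E|U(t,z)-U(t,0)|$ are understood through spatial averages. From $\bar A(0)\lesssim\eps^\delta$,
we get $U\in\{0,1\}$. The bound \eqref{e:mr} passes to the limit by lower semicontinuity, and
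shows that $\mu=\mu_t(dx)\,dt$. It also provides the uniform integrability needed for
$\bar n\asymp1$ to pass to the limit. Hence \eqref{e:scaled}, \eqref{e:mr} and \eqref{e:modulus}
hold for $(U,\mu)$ with $\eps=0$, where $\bar\Gamma$ is now a measure. As $d>\kappa+\delta$, it
follows that
\[
\E\int_0^{t_0}\!\!\iint\frac{|\chi(x)\chi(y)|}{|x-y|^\kappa}\,\mu_t(dx)\mu_t(dy)\,dt<\infty .
\]
For each $\eps$, the increments of $W_\eps$ after time $t$ are independent of the restriction of
the triple to $[0,t]$. This property is preserved in the limit. Moreover, $\mu_t$ has a
predictable version, obtained from backward time averages. The It\^o integral in \eqref{e:limit}
is thus well defined.

The conclusion of Lemma~\ref{lem:approx} also holds for the limit. Step~1 is unchanged, and
\eqref{e:goal} is then the continuity of translations in $L^2$. For fixed $r$ and $h$, the
integral of $\chi\nu^{r,h}$ against $W_\eps$ is a finite sum. It is a function of
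$(\mu_\eps,W_\eps)$ which is continuous at every pair whose first component charges no time
slice. By Lemma~\ref{lem:approx} and Doob's inequality, the integral of $\chi\mu_\eps$ against
$W_\eps$ therefore converges in law, jointly with the triple, to the integral of $\chi\mu$
against $W$. The other terms in the weak formulation of \eqref{e:resc} converge in
$L^1_{\rm loc}(dt)$, and \eqref{e:limit} follows.
\end{proof}

\subsection{Geometry of the interface}

From now on, $A$, $D$ and $m^r$ refer to a limit point $(U,\mu)$. In particular,
$D(t,z)=\mathbb P(U(t,z)\ne U(t,0))$, and \eqref{e:Asub} holds with the same proof. For $r\le1/2$,
set
\[
b_r(t,x)=P_{2r^2}U_t(x)\,\big(1-P_{2r^2}U_t(x)\big).
\]
Apply \eqref{e:mob1} and \eqref{e:bern} to $u_\eps$, conditionally on the past at time $t$, and
let $\eps\to0$. By Fatou's lemma, every continuous $g\colon[0,1/4]\to[0,1]$ satisfies
\begin{equation}\label{e:resp}
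\Big\langle\E\Big[g(b_r(t,0))\,\frac1{r^2}\int_t^{t+r^2}m^r(s,0)\,ds\Big]\Big\rangle
\lesssim r^{-\delta}\big\langle\E\big[(gI)(b_r(t,0))\big]\big\rangle .
\end{equation}
The following lemma shows that regions which are almost pure contribute little to the
right-hand side.

\begin{lemma}\label{lem:tail}
Uniformly over $r\le1/2$ and $\eta\in(0,1)$, we have
$\av{\E[I(b_r)\1_{b_r\le\eta}]}\lesssim\eta^cr^\delta$.
\end{lemma}

\begin{proof}
Let $\rho=2r^2$ and $a=P_\rho U_t(0)=\int p_\rho(y)U(t,y)\,dy$. It suffices to show that, for
$\eta\le1/2$,
\begin{equation}\label{e:tail}
\av{\E[a\1_{a\le\eta}]}\lesssim\eta^cr^\delta .
\end{equation}
Indeed, the same proof applies to $1-a$, and the lemma follows by summing over dyadic values of
$b_r$. Since $a\1_{a\le1/2}\le2b_r$ and $\av{\E b_r}\lesssim r^\delta$, we may assume that $\eta$
is small.

Set $\lambda=\eta^{1/(2d)}$. For $\lambda^2\le1/2$, one has
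$p_{\lambda^2\rho}(y-x)\le\lambda^{-d}e^{|y|^2/\rho}p_\rho(x)$ for all $x$ and $y$. If
$|y|^2\le\frac14\rho\log(1/\eta)$ and $a\le\eta$, then
$P_{\lambda^2\rho}U_t(y)\le\eta^{1/4}\le1/2$. For such $y$, we therefore have
\[
\E[U(t,y)\1_{a\le\eta}]\le2\,\E\big[U(t,y)(1-P_{\lambda^2\rho}U_t(y))\big]=2A(t,\lambda^2r^2).
\]
For the remaining $y$, we use \eqref{e:Asub} to get
\[
\E[U(t,y)\1_{a\le\eta}]\le2\,\E[U(t,y)(1-a)]\le2\int p_\rho(x)D(t,y-x)\,dx
\lesssim(1+|y|/r)A(t,r^2).
\]
Integrating against $p_\rho(y)$ and using $\bar A(\ell^2)\lesssim\ell^\delta$ bounds the left-hand
side of \eqref{e:tail} by a multiple of $(\lambda^\delta+\eta^{1/16})r^\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}, part 3]
By \eqref{e:Asub}, we need to show that $\bar A(r^2)\asymp r^\delta$. The upper bound is part of
\eqref{e:scaled}. For the lower bound, take $g=1$ in \eqref{e:resp}. By \eqref{e:shift} and
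\eqref{e:mr}, the left-hand side is at least $\bar n-o(1)$ as $r\to0$. For small $r$,
Lemma~\ref{lem:tail} thus gives
\[
1\lesssim r^{-\delta}\av{\E I(b_r)}\le\sqrt{\log(e/\eta)}\,r^{-\delta}\bar A(2r^2)+C\eta^c .
\]
Fixing $\eta$ small proves the claim for small $r$. It extends to $r\le1$ by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}, part 4]
Note that $d+1+\kappa/2=d+2-\delta$. On the event $\{\mu=0\}$, the function $U$ is a bounded
solution to the heat equation with initial condition $\theta$. Then $U\equiv\theta$, which
contradicts $U\in\{0,1\}$. Hence $\mu\ne0$ almost surely.

Fix a compact set $\mathfrak K\subset(0,\infty)\times\R^d$, on which constants may now depend.
For $r=2^{-k}$, cover $\mathfrak K$ by a grid of parabolic cells $Q$ of side $r$ in space and $r^2$
in time. Let $Q^*$ be the union of the cylinders $Q_r(p)$ with $p\in Q$.

\emph{Upper bound on the dimension.} Let $\operatorname{osc}Q$ be the average of $|U(p)-U(p')|$
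over $p,p'\in Q^*$. By \eqref{e:modulus}, we have $\sum_Q\E\operatorname{osc}Q\lesssim r^{\delta-d-2}$.
The expected number of cells with $\operatorname{osc}Q\ge1/k$ is therefore
$O(k2^{k(d+2-\delta)})$. Every point of $\cI\cap\mathfrak K$ belongs to such a cell for infinitely
many $k$. Hence $\cI\cap\mathfrak K$ almost surely has zero $s$-dimensional Hausdorff measure for
every $s>d+2-\delta$.

\emph{The measure $\mu$ is carried by $\cI$.} Let $g$ be continuous with
$\1_{[0,\eta/2]}\le g\le\1_{[0,\eta]}$, and set
\[
F_r(t,x)=\frac1{r^2}\int_{t-r^2}^t\int\psi_r(x-y)\,g(b_r(s,y))\,dy\,ds .
\]
By Fubini's theorem, stationarity, \eqref{e:resp} and Lemma~\ref{lem:tail}, we have
$\E\int_{\mathfrak K}F_r\,d\mu\lesssim\eta^c$ for small $r$. Now let $(t,x)\notin\cI$ and $L\ge2$.
If $\iota\in\{0,1\}$ is the majority value of $U$ on $Q_{Lr}(t,x)$, then the average of $|U-\iota|$
over this cylinder vanishes as $r\to0$. Since $b_r\le P_{2r^2}|U-\iota|$, the average of $b_r$
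over $Q_r(t,x)$ is at most $o(1)+Ce^{-cL^2}$. As $L$ is arbitrary, $F_r(t,x)\to1$. By Fatou's
lemma, $\E\mu(\mathfrak K\setminus\cI)\lesssim\eta^c$, and we let $\eta\to0$.

\emph{Lower bound on the dimension.} By Cauchy--Schwarz in time and \eqref{e:scaled},
\[
\E\int_{\mathfrak K}\mu(Q_r(p))\,\mu(dp)\le\sum_Q\E\,\mu(Q^*)^2\lesssim
r^2\cdot r^{-d}\cdot r^{2d-\delta}=r^{d+2-\delta}.
\]
Let $s<d+2-\delta$. Multiplying by $r^{-s}$ and summing over dyadic $r$ shows that, almost
surely, $\mu(Q_r(p))=O(r^s)$ as $r\to0$ for $\mu$-almost every $p$. By the mass distribution
principle, every Borel set of positive $\mu$-measure has dimension at least $s$. This applies to
$\cI$ and completes the proof.
\end{proof}

\end{document}
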